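\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Canonical lifts and Andr\'e--Oort modulo $p$}
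\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ and $p$ be distinct primes. We consider CM points of Siegel modular varieties which are canonical lifts from characteristic $\ell$, and reduce their Galois orbits modulo $p$. We show that, if the points avoid special subvarieties of small degree, the reductions equidistribute along Hecke stable subvarieties. This is a form of Andr\'e--Oort modulo $p$ which applies to every Newton stratum. We also prove the mixing conjecture of Michel and Venkatesh for supersingular reductions, with one split prime and no hypothesis on zeros of $L$-functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}The special fiber of a Shimura variety is partitioned into isogeny classes. Each class is assembled from a Rapoport--Zink space \cite{RZ}, which can be defined group theoretically as in the work of B\"ultel and Pappas \cite{BP}, and from the Hecke correspondences away from $p$. Special points link this picture to characteristic zero. Their position in the Rapoport--Zink space is a local matter. The way in which a whole Galois orbit spreads out in the Hecke direction is a global question, and it is the subject of this paper.

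In characteristic zero, a sequence of special points of $\A_g$ which escapes from every proper special subvariety is Zariski dense; this is the Andr\'e--Oort conjecture, proved by Tsimerman \cite{Ts}. Modulo $p$, one expects the reductions of their Galois orbits to be as spread out as their $p$-divisible groups allow. For the modular curve this goes back to Linnik \cite{Lin}; see Michel \cite{Mi} and Herrero, Menares and Rivera-Letelier \cite{HMR}. Already the product of two modular curves is much harder. Edixhoven and Richard \cite{ER} proved a variant of Andr\'e--Oort modulo primes for it under the generalized Riemann hypothesis. Equidistribution on this product is the ``mixing conjecture'' of Michel and Venkatesh \cite{MV}. Ellenberg, Michel and Venkatesh \cite{EMV} treated small shifts. Khayutin \cite{Kh} proved the archimedean version assuming two split primes and the absence of exceptional zeros, and Blomer, Brumley and Khayutin \cite{BBK} gave a proof under GRH. Simultaneous reductions at \emph{distinct} primes are treated, with two split primes, in \cite{ALMW}. We do not know of an earlier equidistribution result for supersingular reductions of general CM points of $\A_g$, $g\geq 2$.

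\subsection{The main results}

Fix distinct primes $\ell$, $p$, an integer $N\geq 3$ prime to $\ell p$, and a place of $\Qb$ over $p$ with residue field $k$. Reduction at this place is denoted by a bar. Let
\[
\A=\A_{g_1,N}\times\cdots\times\A_{g_r,N}
\]
be a product of Siegel moduli schemes with level $N$ structure. Degrees and heights are taken in a fixed projective embedding of the minimal compactification (see \S\ref{sec:pre}).

\begin{definition}
An \emph{$\ell$-canonical pair} $(x,K)$ consists of a point $x\in\A(\Qb)$ and a number field $K\subset\Qb$ such that, for some embedding $\Qb\hookrightarrow\Qb_\ell$, we have $K\subset\Q_\ell$ and $x$ is the Serre--Tate canonical lift of an ordinary point of $\A(\overline\F_\ell)$.
\end{definition}

This is Linnik's splitting condition. It holds when $x$ has CM by an order which is maximal at $\ell$, in a CM algebra in which $\ell$ splits completely, and $K$ is $\Q$ or the reflex field. We attach two numbers to such a pair.

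\begin{itemize}
\item $\Delta(x)$ is the minimum, over all special subvarieties $Z\neq\A_{\Qb}$ through $x$, of the sum of the degrees of the distinct $\Gal(\Qb/\Q)$-conjugates of $Z$. We allow $Z=\{x\}$.
\item $\kappa(x,K)=[K:\Q]\cdot e(x)\cdot(2+h(x))$, where $h(x)\geq 0$ is the logarithmic Weil height and $e(x)$ is the largest ramification index over $p$ in $\Q(x)$.
\end{itemize}

Let $\nu_{x,K}$ be the distribution of $\overline{\tau x}$, for $\tau$ distributed according to Haar measure on $\Gal(\Qb/K)$. We view this as a probability measure on the countable set $|\A_k|$ of all points of the scheme $\A_k$, which we identify with its irreducible closed subsets. This set is compact for the constructible topology. Hence every sequence of probability measures has a convergent subsequence, where $\nu_i\to\nu$ means that $\nu_i(Z)\to\nu(Z)$ for all Zariski closed $Z$.

The correspondence of Lagrangian $\ell$-isogenies generates an equivalence relation on $|\A_k|$, whose classes we call \emph{Hecke classes}. The union of the members of a finite class $\mathcal C$ is a Hecke stable closed subset. We let $m_{\mathcal C}$ be the probability measure on $\mathcal C$ for which the mass of $V$ is proportional to $\deg V$.

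\begin{theorem}\label{main}
Let $(x_i,K_i)$ be a sequence of $\ell$-canonical pairs with
\begin{equation}\label{generic}
\frac{\log\Delta(x_i)}{\log\kappa(x_i,K_i)}\longrightarrow\infty .
\end{equation}
Then every limit point of the sequence $\nu_i=\nu_{x_i,K_i}$ is a countable convex combination of the measures $m_{\mathcal C}$ attached to finite Hecke classes.
\end{theorem}

The hypothesis of the Andr\'e--Oort conjecture asks that the points escape from special subvarieties, and \eqref{generic} asks for a slow rate of escape. For points with CM by a maximal order, $e(x)$ is bounded and $h(x)$ grows more slowly than any power of the discriminant \cite{Ts}.

\begin{corollary}\label{AO}
Assume \eqref{generic}.

a) If $Z\subset\A_k$ is closed and $\limsup\nu_i(Z)>0$, then $Z$ contains an irreducible component of a Hecke stable closed subset.

b) If $r=1$ and $Z\neq\A_k$ is closed, then the proportion of conjugates of $x_i$ which reduce to an ordinary point of $Z$ tends to $0$.

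c) Let $\Sigma$ be a class, under chains of Lagrangian $\ell$-isogenies, of $r$-tuples of principally polarized supersingular abelian varieties over $k$. Let $w$ be the probability measure on the finite set $\Sigma$ proportional to $1/\#\Aut$. Then, after forgetting level structures,
\[
\nu_i(\{s\})-w(s)\,\nu_i(\Sigma)\longrightarrow 0\qquad\text{for all } s\in\Sigma .
\]
\end{corollary}

For $r=1$ we can take for $\Sigma$ the set of all superspecial points \cite{JZ}. According to the Hecke orbit conjecture of Chai and Oort (see \cite{DvH}), Hecke stable closed subsets are foliated by central leaves; so (a) is an Andr\'e--Oort statement on the leaves. Here are two cases in which the hypotheses become elementary. Recall that a CM field of degree $2g$ is of \emph{Weyl type} if its Galois closure has the largest possible degree $2^g g!$.

\begin{theorem}\label{weyl}
Let $r=1$, $g\geq 2$, $\delta>0$. Suppose that $x_i$ has CM by the maximal order of a field $E_i$ of Weyl type in which $\ell$ splits completely. Let $F_i$ be the maximal real subfield and $K_i$ the reflex field. If $|\disc E_i|\to\infty$ and $\disc F_i\geq|\disc E_i|^\delta$, then \eqref{generic} holds, and so do the conclusions of Theorem \ref{main} and Corollary \ref{AO}.
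\end{theorem}

\begin{theorem}\label{mixing}
Let $O_i$ be orders of conductor prime to $\ell p$ in imaginary quadratic fields $K_i$ in which $\ell$ splits and $p$ does not. Let $A_i$, $A'_i$ be elliptic curves over $\Qb$ with endomorphism ring $O_i$. Suppose that the smallest degree of an isogeny $A_i\to A_i'$ tends to infinity. Then the pairs
\[
(\overline{\tau A_i},\overline{\tau A_i'}),\qquad \tau\in\Gal(\Qb/K_i),
\]
equidistribute in $\Sigma\times\Sigma$ for $w\times w$. Here $\Sigma$ is the set of all supersingular elliptic curves over $k$.
\end{theorem}

Theorem \ref{mixing} is the mixing conjecture for supersingular reductions, under Linnik's condition at a single prime.

We should say what we do not prove. We cannot dispense with the split prime $\ell$. Outside of Theorem \ref{mixing}, we do not treat sequences which escape from special subvarieties more slowly than \eqref{generic} allows. We also consider only Siegel varieties, although canonical lifts now exist on general Shimura varieties at large primes \cite{MY}.

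\subsection{The method}

The Frobenius at $\ell$ moves a canonical lift by an $\ell$-isogeny. So each conjugate of $x$ is the start of a non-backtracking path of isogenies which stays in the Galois orbit. If the orbit is badly distributed modulo $p$, many of these paths are atypical, and atypical paths are exponentially rare. This much is Linnik's method, in the form given in \cite{EMV}. It is classically completed by Linnik's ``basic lemma'', a bound for representation numbers of quadratic forms, whose analogue is the main obstacle in higher dimensions.

We replace the basic lemma by an argument from transcendence theory. Paths of length $n$ are points of a cover $Y_n$ of $\A$, and the atypical ones lie on a subvariety of $Y_{n,k}$ of exponentially small relative degree. We construct a modular form on $Y_n$, of weight $O(n)$ and small height, which vanishes $p$-adically to exponentially large order along this subvariety. By the product formula, the form vanishes on the Galois orbit. We then show that this forces $x$ onto a special subvariety of small degree.

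Playing $p$-adic divisibility of an auxiliary polynomial against a height is an idea of Dobrowolski \cite{Do}. In the last step we use Edixhoven's idea of comparing a variety with its Hecke translate \cite{Ed}, and the relation between Frobenius and linearity found by Moonen \cite{Mo2}.

The paper is arranged as follows. In \S\ref{sec:pre} we introduce the spaces of paths. In \S\ref{sec:zero} we study canonical lifts on hypersurfaces. In \S\ref{sec:nc} we construct the auxiliary form and prove our substitute for the basic lemma. Theorem \ref{main} is proved in \S\ref{sec:equi}, and Theorems \ref{weyl} and \ref{mixing} in \S\ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

We write $W=W(k)$. The letters $C$, $C_0$, $C_1,\ldots$ denote positive constants which depend only on $\A$, $\ell$, $p$, and on any other data that we indicate. Their values can change from line to line.

\subsection{Spaces of paths}

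\subsubsection{}
We take $\A_{g,N}$ to be the moduli scheme over $\Z[1/N]$ of principally polarized abelian schemes $A$ with a symplectic isomorphism $\alpha:(\Z/N)^g\times\mu_N^g\to A[N]$. Then $\A$ is smooth with geometrically irreducible fibers. Let $d$ be its relative dimension and set $q=\ell^d$. We view an $r$-tuple as a single abelian scheme with a product decomposition, and all subgroups are required to respect this decomposition.

Let $Y_n$ be the scheme over $\Z[1/N\ell]$ which classifies points $(A,\alpha)$ of $\A$ together with a maximal isotropic subgroup $H\subset A[\ell^n]$ which is \'etale locally free over $\Z/\ell^n$. So $Y_0=\A$. Equivalently, $Y_n$ classifies paths
\[
A=A_0\to A_1\to\cdots\to A_n,\qquad A_j=A/H[\ell^j],
\]
of Lagrangian $\ell$-isogenies in which each kernel is transversal to the kernel of the dual of the preceding isogeny. Along an isogeny $\phi$ of the path, we transport the level structure by $\alpha\mapsto\phi\circ\alpha\circ\mathrm{diag}(1,\ell^{-1})$.

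Taking subpaths gives finite \'etale maps
\[
\pi_{i,j}:Y_n\to Y_{j-i},\qquad \pi_j=\pi_{j,j}:Y_n\to\A .
\]
Both maps $\pi_{0,1},\pi_{1,2}:Y_2\to Y_1$ have degree $q$, the number of Lagrangians transversal to a given one. For $n\geq1$,
\begin{equation}\label{fiber}
Y_{n+1}=Y_n\times_{\pi_{n-1,n},\,Y_1,\,\pi_{0,1}}Y_2 .
\end{equation}
The fibers of $Y_n$ are geometrically irreducible, since this holds for principal level and the symplectic group is transitive on the subgroups $H$. The Hecke classes are generated by $\pi_0(y)\sim\pi_1(y)$, for $y\in|Y_{1,k}|$.

\subsubsection{}\label{compact}
We will use the following facts from \cite[Ch.~IV, V]{FC} and \cite[Ch.~6, 7]{Lan}. Over $\Z_{(p)}$, the scheme $Y_n$ has a projective minimal compactification $Y_n^*$, on which a power $L$ of the Hodge line bundle is ample. The maps $\pi_{i,j}$ extend to finite maps, and $\pi_{i,j}^*L\cong L$.

Over $W$, there are smooth projective toroidal compactifications $\overline Y_n\to Y_n^*$. Having fixed $\overline\A$, we can choose them so that $\pi_0$ extends to $\overline Y_n\to\overline\A$. By the Kodaira--Spencer isomorphism, the bundle of logarithmic differentials of $\overline Y_n$ is the pull-back of that of $\overline\A$.

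We fix $L$ large enough that it is very ample on $\A^*$ and that there are sections
\[
f_1,\ldots,f_t\in H^0(Y_2^*,L),\qquad t\geq q,
\]
which generate $L$, with $f_1,\ldots,f_q$ linearly independent over $\pi_{0,1}^*\Q(Y_1)$. The height $h$ is defined by a basis of $H^0(\A^*,L)$.

For an irreducible closed subset $V$ of a geometric fiber of $Y_n$, we let $\deg V\geq1$ be the $L$-degree of its closure in $Y_n^*$. The degree of an arbitrary closed subset of a fiber is the sum of the degrees of all its geometric irreducible components. If $\pi$ is one of the maps $\pi_{i,j}$, then $\deg V=[V:\pi(V)]\deg\pi(V)$. If a section of $L^b$ on $Y_n^*$ is not identically zero on $V$, then its zero set in $V$ has degree at most $b\deg V$.

\subsection{Canonical lifts}

\subsubsection{}\label{canonical}
Let $(x,K)$ be $\ell$-canonical and fix an embedding $\Qb\hookrightarrow\Qb_\ell$ as in the definition. Let $\sigma\in\Gal(\Qb/K)$ be induced by a lift of the arithmetic Frobenius. The connected part of $A[\ell^n]$ defines a point $x^{(n)}\in Y_n(\Qb)$ over $x$. The quotient of a canonical lift by the connected part of its $\ell$-torsion is the canonical lift of the Frobenius twist. Hence
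\begin{equation}\label{shift}
\pi_{j,j+m}(x^{(n)})=\sigma^j(x^{(m)}).
\end{equation}
(The factor $\ell^{-1}$ in the level structure accounts for the action of $\sigma$ on $\mu_N$.) On the Serre--Tate formal tori, passing to this quotient is $\ell$ times an isomorphism \cite[\S4.1]{Ka}.

The point $x$ is a CM point, so it is integral at all places over $p$. Since $Y_n\to\A$ is finite \'etale over $\Z_{(p)}$, the same holds for $x^{(n)}$, and the ramification indices of $\Q(x^{(n)})$ over $p$ are at most $e(x)$. We write $\nu^{(n)}_{x,K}$ for the distribution of $\overline{\tau x^{(n)}}\in Y_n(k)$, $\tau\in\Gal(\Qb/K)$. By \eqref{shift} and the invariance of Haar measure,
\begin{equation}\label{stationary}
(\pi_{j,j+m})_*\,\nu^{(n)}_{x,K}=\nu^{(m)}_{x,K}.
\end{equation}

\section{Canonical lifts on hypersurfaces}\label{sec:zero}

This section takes place in characteristic zero. We fix a canonical lift $x$ as in \ref{canonical}. For a closed subset $V\subset\A_\Q$, we set
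\[
V^+=V\cup\pi_0(\pi_1^{-1}V),
\]
where $\pi_0,\pi_1:Y_1\to\A$. Then $\deg V^+\leq C\deg V$.

\subsection{A smoothness criterion}

\begin{lemma}\label{smooth}
Let $V\subset\A_\Q$ be closed, irreducible over $\Q$, and contain $x$. If $V^+$ is smooth at $x$, then the geometric component of $V$ through $x$ is special.
\end{lemma}

\begin{proof}
Both $V$ and $V^+$ have pure dimension $s=\dim V$. So they have the same germ at $x$, and $V$ is smooth at all conjugates of $x$. The set $\pi_1^{-1}V$ contains $x^{(1)}$ by \eqref{shift}, and it is contained in $\pi_0^{-1}V^+$. It follows that $\pi_1^{-1}V$ and $\pi_0^{-1}V$ have the same germ at $x^{(1)}$, and hence at each of its conjugates.

Choose $m\geq1$ with $\sigma^mx=x$. Applying the above to each edge of the path $x^{(m)}$, we see that the germ of $V$ at $x$ is preserved by the branch
\[
\gamma=\pi_m\circ\pi_0^{-1}
\]
of the correspondence $Y_m$ through $x^{(m)}$. The differential of $\gamma$ at $x$ is defined over $\Qb$. By \ref{canonical}, over $\Qb_\ell$ it is $\ell^m$ times an automorphism of a lattice. Thus all its eigenvalues have $\ell$-adic absolute value $\ell^{-m}$.

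Now embed $\Qb$ in $\mathbb C$. Realize the universal cover of $\A(\mathbb C)$ as a bounded convex domain $\mathcal D$ in the tangent space $T$, by the Harish-Chandra embedding centered at a point over $x$. There $\gamma$ is an automorphism of $\mathcal D$ which fixes the origin, so it is linear.

Let $U\subset T$ be the tangent space of $V$. Suppose that the projection $T\to T/U$ is not zero on the germ of $V$. Its leading term is then a non-zero $\gamma$-equivariant map $\Sym^jU\to T/U$ with $j\geq2$. So an eigenvalue of $\gamma$ is a product of $j$ eigenvalues, which is impossible in view of their $\ell$-adic absolute values.

Therefore $U\cap\mathcal D$ is an analytic component of the preimage of the geometric component $Z$ of $V$ through $x$. A subvariety whose preimage has an algebraic component is weakly special \cite[Theorem 1.2]{UY}, and a weakly special subvariety containing a CM point is special \cite[Theorem 4.3]{Mo1}. So $Z$ is special.
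\end{proof}

\subsection{The degree bound}

\begin{proposition}\label{zero}
Suppose that $x$ lies on a closed subset of $\A_\Q$ of pure codimension one and degree $\delta$. Then $\Delta(x)\leq(2\delta)^C$.
\end{proposition}

\begin{proof}
Let $V\ni x$ be closed and irreducible over $\Q$, of dimension $s<d$. If $V^+$ is smooth at $x$, then $\Delta(x)\leq\deg V$ by Lemma \ref{smooth}. This is always the case when $s=0$.

Suppose that $V^+$ is singular at $x$. A general linear projection over $\Q$ maps the projective closure of $V^+$ finitely and birationally onto a reduced hypersurface $G=0$ in $\mathbb P^{s+1}$, of degree $\deg V^+$. This map is an isomorphism over the smooth locus of the hypersurface. So all partial derivatives of $G$ vanish at the image of $x$. A general rational linear combination of them does not vanish on any component. It cuts out on $V$ a closed subset of pure dimension $s-1$ and degree at most $C(\deg V)^2$, which is defined over $\Q$ and contains $x$.

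Replace $V$ by a $\Q$-irreducible component of this subset through $x$, and repeat. Starting from the given hypersurface, the process stops after fewer than $d$ steps, at a variety of degree at most $(C\delta)^{2^d}$.
\end{proof}

\section{Non-concentration modulo $p$}\label{sec:nc}

\subsection{Vanishing along a subvariety of the special fiber}

We first count the conditions that make a modular form $p$-adically small near a subvariety of $Y_{n,k}$. The bound has to be uniform in $n$ and in the subvariety, which can be singular and need not be proper.

\begin{lemma}\label{jets}
Let $V\subset Y_{n,k}$ be irreducible and closed, with generic point $\eta$. Let $(\mathcal O,\m)$ be the local ring of $Y_{n,W}$ at $\eta$. For $m,j\geq1$, the image of
\[
H^0(Y^*_{n,W},L^m)\longrightarrow L^m\otimes\mathcal O/\m^j
\]
is a $W$-module of length at most $C(m+j)^{2d+1}\deg V$.
\end{lemma}

\begin{proof}
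Let $\widetilde V$ be the normalization of the closure of $V$ in $\overline Y_n$. Write $\Omega=\Omega^1_{\overline Y_n/W}$.

\smallskip
\emph{Step 1. Leading terms.}
The ring $\mathcal O$ is regular and $p\notin\m^2$. Since $k$ is perfect, $\mathcal N=\m/(\m^2+p\mathcal O)$ is a subspace of $\Omega\otimes k(V)$. We refine the $\m$-adic filtration by the ideals
\[
J_{a,b}=p^a\m^b+\m^{a+b+1},\qquad a,b\geq0,
\]
ordered first by $a+b$ and then by $a$. The quotient of $J_{a,b}$ by the next ideal is $\Sym^b\mathcal N$. So a global section $F$ of $L^m$ which lies in $J_{a,b}L^m$ has a leading term in $L^m\otimes\Sym^b\Omega\otimes k(V)$.

\smallskip
\emph{Step 2. Leading terms are regular on $\widetilde V$.}
It is enough to check this at a point $\xi\in\widetilde V$ of codimension one. Near the image of $\xi$ in $\overline Y_n$, choose \'etale coordinates $t_1,\ldots,t_d$ over $W$ and a trivialization of $L$. Let $\partial^{[\beta]}$ be the corresponding divided power derivatives. These are $W$-linear and send $\m^i$ into $\m^{i-|\beta|}$. Hence, for $|\beta|=b$,
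\[
\partial^{[\beta]}F\equiv p^ac_\beta\pmod{\m^{a+1}},
\]
where $c_\beta\in\mathcal O$ reduces to the coefficient $\bar c_\beta\in k(V)$ of $dt^\beta$ in the leading term.

Write the completed local ring of $\widetilde V$ at $\xi$ as $k'[[s]]$, with $k'\supset k$. Let $\Lambda$ be a Cohen ring of $k'$ and set $R=\Lambda[[s]]$. By smoothness, the map $\Spec k'[[s]]\to\overline Y_n$ lifts to $\Spec R$. The lift sends the prime $pR$ to $\eta$, so it maps $\m$ into $pR_{(p)}$. The function $\partial^{[\beta]}F$ is regular near the image of $\xi$. Its pull-back therefore lies in
\[
R\cap p^aR_{(p)}=p^aR .
\]
Dividing by $p^a$ and reducing modulo $p$, we find $\bar c_\beta\in k'[[s]]$, as required.

It follows that the length in the statement is at most
\begin{equation}\label{sum}
\sum_{a+b<j}h^0(\widetilde V,L^m\otimes\Sym^b\Omega).
\end{equation}

\smallskip
\emph{Step 3. Counting sections.}
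The push-forward to $\A^*_W$ of the logarithmic tangent bundle of $\overline\A$ is coherent. So there is an integer $c$, depending only on $\A$, such that its twist by $L^c$ is globally generated. By \ref{compact}, pulling back sections gives a map $\Omega\to(L^c)^{\oplus d}$ on $\overline Y_n$ which is an isomorphism at $\eta$. On $\widetilde V$, it embeds $L^m\otimes\Sym^b\Omega$ in a sum of at most $(b+1)^{d-1}$ copies of $L^{m+cb}$.

A globally generated big line bundle $M$ on an integral projective variety of dimension $s$ has $h^0(M)\leq(M^s)+s$. Indeed, its sections map the variety onto a non-degenerate subvariety of projective space, whose degree exceeds its codimension. So each of the at most $j^2$ terms of \eqref{sum} is bounded by $j^{d-1}((m+cj)^d+d)\deg V$.
\end{proof}

\subsection{The auxiliary form}

The next result takes the place of Linnik's basic lemma. Note that $\deg Y_{n,k}$ is a constant multiple of $q^n$, for $n\geq1$.

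\begin{theorem}\label{basic}
For every $c>0$ there is $C=C(c)$ with the following property. Let $(x,K)$ be an $\ell$-canonical pair and $n$ an integer with
\[
C\log\kappa(x,K)\leq n\leq C^{-1}\log\Delta(x).
\]
Let $Z\subset Y_{n,\F_p}$ be a closed subset with $\deg Z\leq\exp(-cn)\,q^n$. Then
\[
\nu^{(n)}_{x,K}(Z)\leq\exp(-n/C).
\]
\end{theorem}

\begin{proof}
Since $\kappa\geq2$, we can ensure that $n$ is large in terms of $c$ by increasing $C$. Set
\[
j=\lfloor\exp(cn/(2d+2))\rfloor .
\]

\emph{Step 1. Construction of the form.}
For $I=(i_0,\ldots,i_{n-2})\in\{1,\ldots,q\}^{n-1}$, put
\[
f_I=\prod_{a=0}^{n-2}\pi_{a,a+2}^*f_{i_a}\in H^0(Y_n^*,L^{n-1}).
\]
By \eqref{fiber} and induction on $n$, these $q^{n-1}$ sections are linearly independent over $\Q$.

Let $\Gamma$ be the image of their $\Z$-span in $\bigoplus_\eta L^{n-1}\otimes\mathcal O_{Y_n,\eta}/\m_\eta^j$, where $\eta$ runs over the generic points of $Z$. This is a finite $p$-group. Tensoring the direct sum with the flat $\Z_p$-algebra $W$ gives the corresponding sum over the generic points of $Z_k$. By Lemma \ref{jets},
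\[
\log_p\#\Gamma=\mathrm{length}_W(\Gamma\otimes_{\Z_p}W)\leq C_0(n+j)^{2d+1}\exp(-cn)\,q^n .
\]
For large $n$, this gives $\#\Gamma<2^{q^{n-1}}$. So two different subsums of $\sum_If_I$ have the same image in $\Gamma$. Their difference is a section
\[
F=\sum_I\epsilon_If_I\neq0,\qquad\epsilon_I\in\{0,\pm1\},
\]
which lies in $\m_\eta^jL^{n-1}$ for all $\eta$. In a regular local ring, the $j$-th symbolic power of a prime ideal is contained in the $j$-th power of the maximal ideal \cite[(38.3)]{Na}. Hence
\begin{equation}\label{order}
F\in\m_z^jL^{n-1}\qquad\text{for every closed point }z\in Z .
\end{equation}

\emph{Step 2. The form does not vanish at $x^{(n)}$.}
The variety $Y_{n,\Q}$ is irreducible. If $F(x^{(n)})=0$, then the image of the divisor of $F$ under $\pi_0$ is a hypersurface through $x$, defined over $\Q$, of degree at most $C_1nq^n$. By Proposition \ref{zero}, $\log\Delta(x)\leq C_2n$. This is excluded if $C>C_2$.

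\smallskip
\emph{Step 3. The product formula.}
Let $E=\Q(x^{(n)})$. For a place $v$ of $E$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and put $d_v=[E_v:\Q_v]/[E:\Q]$. View $F$ as a section of $\bigotimes_a\pi_{a,a+2}^*L$ and set
\[
\|F\|_v=\frac{|F(x^{(n)})|_v}{\prod_{a=0}^{n-2}\max_{i\leq t}|f_i(\pi_{a,a+2}x^{(n)})|_v}.
\]
By \eqref{shift}, the points $\pi_{a,a+2}x^{(n)}$ are conjugates of $x^{(2)}$. Their height with respect to $f_1,\ldots,f_t$ is $h(x)+O(1)$. So the product formula gives
\[
\sum_vd_v\log\|F\|_v\geq-(n-1)(h(x)+C_3).
\]

At archimedean places we have $\|F\|_v\leq q^{n-1}$, and at finite places $\|F\|_v\leq1$. Suppose that $v$ lies over $p$ and that $x^{(n)}$ reduces at $v$ to a point of $Z$. The $f_i$ generate $L$, and the ramification index of $v$ is at most $e(x)$. So \eqref{order} gives $\|F\|_v\leq p^{-j/e(x)}$.

The sum of $d_v$ over these places is the proportion $\rho$ of elements $\tau\in\Gal(\Qb/\Q)$ with $\overline{\tau x^{(n)}}\in Z$. We obtain
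\[
\rho\,\frac{j\log p}{e(x)}\leq n(h(x)+C_3+\log q).
\]
Therefore
\[
\nu^{(n)}_{x,K}(Z)\leq[K:\Q]\,\rho\leq C_4\,\frac{n\,\kappa(x,K)}{j}.
\]
Since $\kappa(x,K)\leq\exp(n/C)$, the right hand side is at most $\exp(-n/C)$ when $C$ is large.
\end{proof}

\section{Equidistribution}\label{sec:equi}

In this section, all schemes are over $k$.

\subsection{Atypical paths}

We need a large deviation estimate in which the size of a set of paths is measured by degree.

\begin{proposition}\label{deviation}
Let $u:|Y_2|\to[-2,2]$ be a constructible function whose sum over each geometric fiber of $\pi_{0,1}$ is zero. Define
\[
S_n=\sum_{a=0}^{n-2}u\circ\pi_{a,a+2}\quad\text{on }|Y_n| .
\]
For $0<\epsilon<1$ and all large $n$, the points $z\in Y_n(k)$ with $S_n(z)\geq\epsilon n$ lie in a closed subset $Z_n$, defined over $\F_p$, with
\[
\deg Z_n\leq\exp(-\epsilon^2n/9)\,q^n .
\]
\end{proposition}

\begin{proof}
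Choose sections $s_1,\ldots,s_m$ of some power $L^b$ on $Y_2^*$ such that the value of $u$ at a point depends only on which $s_i$ vanish there. The \emph{pattern} of a point of $Y_n$ is the set of pairs $(i,a)$ for which $\pi_{a,a+2}^*s_i$ vanishes at that point. The pattern determines $S_n$.

We construct finite families $\mathcal F_n$ of irreducible closed subsets of $Y_n$, with repetitions allowed. Start with $\mathcal F_1=\{Y_1\}$. For $V\in\mathcal F_n$, we put the following in $\mathcal F_{n+1}$:
\begin{itemize}
\item[(i)] the irreducible components $V'$ of the preimage of $V$ in $Y_{n+1}$;
\item[(ii)] all $V''$ obtained from such a $V'$ by one or more cuts, provided the pattern of $\pi_{0,n}(V'')$ equals that of $V$. A \emph{cut} replaces a variety by a component of the zero set of a section $\pi_{n-1,n+1}^*s_i$ which is not identically zero on it.
\end{itemize}
Here, the pattern of a variety is that of its generic point.

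Every $z\in Y_n(k)$ lies on a member of $\mathcal F_n$ with the same pattern as $z$. Indeed, let $z\in Y_{n+1}(k)$, choose such a member $V$ for $\pi_{0,n}(z)$, and choose $V'\ni z$. Cut by sections which vanish at $z$ for as long as possible, always keeping a component through $z$. The result has the pattern of $z$.

Put $\theta=\epsilon/4$ and
\[
a_n(s)=q^{-n}\sum_{V\in\mathcal F_n,\ \dim V=s}\exp(\theta S_n(V))\deg V .
\]
For the components in (i), write $u(V')$ for $u(\pi_{n-1,n+1}V')$. By \eqref{fiber}, we have
\[
\deg V'=[V':V]\deg V,\qquad\sum_{V'}[V':V]=q,\qquad\sum_{V'}[V':V]\,u(V')=0 .
\]
Hoeffding's lemma then gives
\[
q^{-1}\sum_{V'}[V':V]\exp(\theta u(V'))\leq\exp(2\theta^2).
\]
The varieties in (ii) have smaller dimension than $V$ and satisfy $S_{n+1}(V'')\leq S_n(V)+2$. The sum of their degrees is at most $d(mb)^dq\deg V$. Hence, with constants depending on $u$,
\[
a_{n+1}(s)\leq\exp(2\theta^2)\,a_n(s)+C\sum_{s'>s}a_n(s').
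\]
By descending induction on $s$, we get $\sum_sa_n(s)\leq Cn^d\exp(2\theta^2n)$. So the members of $\mathcal F_n$ with $S_n(V)\geq\epsilon n$ have total degree at most
\[
Cn^d\exp\big((2\theta^2-\theta\epsilon)n\big)q^n=Cn^d\exp(-\epsilon^2n/8)\,q^n .
\]
Their union contains the points in question. It is defined over any finite field over which the $s_i$ are defined. We take for $Z_n$ the union of its conjugates over $\F_p$, whose number is bounded independently of $n$.
\end{proof}

\subsection{Stationary measures}

\subsubsection{}
Consider the non-backtracking random walk on the countable set $|Y_1|$. Its transition probabilities are
\[
P(y,y')=q^{-1}\sum_z[z:y],
\]
where $z$ runs over the points of $|Y_2|$ with $\pi_{0,1}(z)=y$ and $\pi_{1,2}(z)=y'$. If $P(y,y')>0$, we call $y$ a \emph{predecessor} of $y'$, and $y'$ a \emph{successor} of $y$. For a constructible function $f$, the function $Pf$ is the average of $f\circ\pi_{1,2}$ over the geometric fibers of $\pi_{0,1}$, and it is again constructible. Since $\pi_{1,2}$ also has degree $q$, we have
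\begin{equation}\label{invariant}
\sum_y\deg(y)\,P(y,y')=\deg(y').
\end{equation}

\begin{lemma}\label{markov}
If $\lambda$ is a probability measure on $|Y_1|$ which is stationary for $P$, then $\pi_{0*}\lambda$ is a convex combination of measures $m_{\mathcal C}$.
\end{lemma}

\begin{proof}
Write $\lambda(y)=c(y)\deg y$. By stationarity and \eqref{invariant}, $c(y')$ is an average, with positive weights, of the values of $c$ at the predecessors of $y'$. Since $\deg\geq1$, the function $c$ is summable. So it attains its maximum on a finite set $M$, and $M$ contains all predecessors of its elements. Summing \eqref{invariant} over $y'\in M$, we see that $M$ contains all their successors too. Removing $M$ and repeating the argument, we find that $c(y)=c(y')$ whenever $P(y,y')>0$.

Any two Lagrangians in a symplectic space over $\F_\ell$ have a common Lagrangian complement. (Decompose the space into symplectic planes compatibly with both. Each plane has at least three lines.) Thus two points of $|Y_1|$ with the same image under $\pi_0$ have a common predecessor. So $c=c_0\circ\pi_0$ for a function $c_0$ on $|\A|$.

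Every $y$ has a successor lying over $\pi_1(y)$. Hence $c_0$ is constant on Hecke classes. Finally,
\[
(\pi_{0*}\lambda)(V)=[Y_1:\A]\,c_0(V)\deg V ,
\]
and a class on which $c_0>0$ is finite because the total mass is finite.
\end{proof}

\subsection{The proof of the main theorem}

\subsubsection{}
We now prove Theorem \ref{main}. After passing to a subsequence, we can assume that $\lambda_i=\nu^{(1)}_{x_i,K_i}$ converges to a probability measure $\lambda$ on $|Y_1|$. By Lemma \ref{markov}, it is enough to show that $\lambda$ is stationary. A measure on $|Y_1|$ is determined by its values on constructible sets. So we have to show that $\lambda_i(f-Pf)\to0$ for every constructible $f$ with $|f|\leq1$.

Set $u=f\circ\pi_{1,2}-(Pf)\circ\pi_{0,1}$. This function satisfies the hypothesis of Proposition \ref{deviation}, and by \eqref{stationary},
\[
\nu^{(n)}_{x_i,K_i}(S_n)=(n-1)\,\lambda_i(f-Pf).
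\]
Fix $0<\epsilon<1$. Let $C$ be the constant of Theorem \ref{basic} for $c=\epsilon^2/9$, and take $n=\lfloor C^{-1}\log\Delta(x_i)\rfloor$. By \eqref{generic}, $n$ tends to infinity with $i$, and $n\geq C\log\kappa(x_i,K_i)$ for large $i$. So Theorem \ref{basic} applies to the set $Z_n$ of Proposition \ref{deviation}.

We have $S_n<\epsilon n$ at the closed points outside $Z_n$, and $S_n\leq2n$ everywhere. Therefore
\[
(n-1)\,\lambda_i(f-Pf)\leq\epsilon n+2n\exp(-n/C).
\]
This gives $\limsup\lambda_i(f-Pf)\leq\epsilon$. We conclude by letting $\epsilon\to0$ and applying the same argument to $-f$. \qed

\subsubsection{}
Let us deduce Corollary \ref{AO}. We can assume that $\nu_i$ converges to a measure $\nu$. Part (a) is immediate.

Suppose that (b) fails. Then some finite Hecke class has a generically ordinary member of dimension less than $d$. The union of this class is a proper closed subset which contains an ordinary point together with its orbit under Lagrangian $\ell$-isogenies. These isogenies generate all $\ell$-power Hecke correspondences. This contradicts Chai's theorem that the $\ell$-power Hecke orbit of an ordinary point is Zariski dense in $\A_g$ \cite{Ch}.

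For (c), observe that each $m_{\mathcal C}$ is stationary for the random walk which divides by a uniformly chosen Lagrangian subgroup. So the measure induced by $\nu$ on $\Sigma$ is stationary for this walk. The walk on $\Sigma$ is irreducible, and dual isogenies show that it is reversible with respect to $w$. Hence the induced measure is a multiple of $w$. \qed

\begin{remark}
Some condition on $e(x)$ is needed. Let $A$ be a CM elliptic curve which is canonical at $\ell$ and supersingular at $p$, and let $A'$ be its quotient by a cyclic subgroup of order $p^{2i}$. The points $(A,A')$ can be chosen to escape from all special subvarieties. Yet $\overline{\tau A}\cong\overline{\tau A'}$ for every $\tau$.
\end{remark}

\section{Applications}\label{sec:app}

We will use two estimates of Tsimerman \cite{Ts}, which rest on the averaged Colmez formula. Let $x\in\A_g(\Qb)$ be simple, with CM by the maximal order of a field $E$. Then the Faltings height of $x$, and hence $h(x)$, is at most $|\disc E|^{o(1)}$. Also, the number of conjugates of $x$ is $\gg_g|\disc E|^{\delta_g}$, for some $\delta_g>0$.

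\subsection{CM fields of Weyl type}

\subsubsection{}
We prove Theorem \ref{weyl}. Since $\ell$ splits completely, the idempotents of $O_{E_i}\otimes\Z_\ell$ split the $\ell$-divisible group into factors of height one. So $x_i$ is a canonical lift. Also $K_i\subset\Q_\ell$ and $[K_i:\Q]\leq2^g$.

By the main theorem of complex multiplication, the field of moduli of the polarized abelian variety lies in the Hilbert class field of $K_i$. The level structure adds an extension of bounded degree. So $e(x_i)$ is bounded, and
\[
\log\kappa(x_i,K_i)=o(\log|\disc E_i|).
\]

It remains to bound $\Delta(x_i)$ from below by a positive power of $|\disc E_i|$. For $Z=\{x_i\}$, this is the bound on the number of conjugates. By \cite[Lemma 3.5]{CO}, any other proper special subvariety $Z$ through $x_i$ is a Hilbert modular variety for $F_i$. Its stabilizer in $\mathrm{Sp}_{2g}(\Z)$ contains, with index at most $g$, a subgroup of $\mathrm{SL}_2(F_i)$ which preserves an $O_{F_i}$-lattice. The degree of $Z$ is proportional to its volume, so Siegel's formula \cite[IV.1]{vdG} gives
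\[
\deg Z\gg_g|\zeta_{F_i}(-1)|\gg_g(\disc F_i)^{3/2}\geq|\disc E_i|^{3\delta/2}.
\]
This proves \eqref{generic}. \qed

\subsection{The mixing conjecture}

We prove Theorem \ref{mixing}, dropping the index $i$ from the notation. Let $D$ be the discriminant of $O$, and $M$ the smallest degree of an isogeny $A\to A'$. Then $M\leq|D|^{1/2}$, so $|D|\to\infty$.

Choose level structures. Then $A$, $A'$ and $(A,A')$ give $\ell$-canonical pairs with the field $K$. Their ramification over $p$ is bounded, since $p$ is prime to the conductor. Their heights are $|D|^{o(1)}$, by the estimate above and an isogeny of degree at most $|D|$ to a curve with maximal order. So $\log\kappa=o(\log|D|)$ for all three. By Siegel's theorem, the class number of $O$ is $|D|^{1/2+o(1)}$. In particular, Corollary \ref{AO}~(c) shows that each of $A$ and $A'$ equidistributes in $\Sigma$.

After passing to a subsequence, either $\log M/\log|D|$ is bounded away from $0$ or it tends to $0$.

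\subsubsection{Large isogeny degree}
In the first case, consider $x=(A,A')$. A proper special subvariety through $x$ either has a constant coordinate, or lies over a modular correspondence of degree at least $M$. So $\Delta(x)$ is at least a positive power of $|D|$, and \eqref{generic} holds.

The $\ell$-isogeny graph on $\Sigma$ is connected and not bipartite \cite{Pi}. Hence $\Sigma\times\Sigma$ is a single class, and Corollary \ref{AO}~(c) gives the result.

\subsubsection{Small isogeny degree}\label{small}
Now suppose that $\log M=o(\log|D|)$. Here we follow the strategy of \cite{EMV}, using Theorem \ref{basic} for the modular curve and the point $x$ given by $A$.

Write $A'=A/A[\mathfrak a]$, with $\mathfrak a$ a primitive invertible ideal of norm $M$. Let $\mathfrak l$ be the prime over $\ell$ with $\sigma A=A/A[\mathfrak l]$. After exchanging $A$ and $A'$ if necessary, we have
\[
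\mathfrak a=\mathfrak l^b\,\mathfrak p^\iota\,\mathfrak c .
\]
Here $A[\mathfrak c]$ is cyclic of order $M'$ prime to $\ell p$, and $\iota\in\{0,1\}$, with $\iota=0$ unless $p$ ramifies as $\mathfrak p^2$. We can assume that $\iota$ is constant, and that either $b\to\infty$, or $b$ is constant and $M'\to\infty$.

Let $\varphi,\psi:\Sigma\to[-1,1]$, with $\psi$ of mean zero for $w$. We have to show that the average of
\[
\varphi(\overline{\tau A})\,\psi(\overline{\tau A'})
\]
over $\tau\in\Gal(\Qb/K)$ tends to $0$. The ideal $\mathfrak p$ acts on reductions by the Frobenius twist, which preserves $w$. Replacing $\psi$ by its twist, we can assume that $\iota=0$.

Choose a supersingular point $z=(B_0\to\cdots\to B_n)$ of $Y_n(k)$ and a cyclic subgroup $H\subset B_0$ of order $M'$, both uniformly at random. Let $B'_j$ be the quotient of $B_j$ by the image of $H$, and set
\[
X_j=\varphi(B_j)\,\psi(B'_{j+b}),\qquad S(z,H)=\sum_{j=0}^{n-b-1}X_j .
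\]

\begin{lemma}\label{chernoff}
Given $0<\epsilon<1$, there is $c>0$ such that, far enough along our sequence and for all large $n\geq2b$, the probability that $|S|>\epsilon n$ is at most $\exp(-cn)$.
\end{lemma}

\begin{proof}
The pairs (supersingular curve, cyclic subgroup of order $M'$) form the class set of an Eichler order. By Eichler's correspondence and the Ramanujan bound in weight two (see \cite{Pi}), the functions of mean zero on paths of such pairs lie in tempered representations of $\mathrm{PGL}_2(\Q_\ell)$. So, on paths of any fixed length, the $m$-th step of the non-backtracking walk has $L^2$-norm at most $\rho_m$ on functions of mean zero, where $\rho_m\to0$ uniformly in $M'$ \cite{CHH}.

Suppose first that $b\to\infty$. Condition on $H$ and on the path up to $B_t$. The continuation of $(B_j')$ is then a uniform non-backtracking walk on the fixed finite graph $\Sigma$. So there is a fixed $m$ such that the conditional expectation of $\psi(B'_{t+m})$ is at most $\epsilon/2$ in absolute value. When $b\geq m$, the same bound holds for the expectation of $X_j$ conditioned on $H$ and the path up to $B_{j+b-m}$. Azuma's inequality, applied to each residue class of $j$ modulo $m$, gives the result.

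Suppose now that $b$ is constant. The subpaths of length $b+1$, together with the image of $H$, form a stationary Markov chain with transition operator $Q$, and $X_j$ is a function $X$ of its $j$-th state. The mean $\overline X$ is a matrix coefficient, between $\varphi$ and $\psi$, of the averaging operator over cyclic isogenies of degree $\ell^bM'$. By the Ramanujan bound, $\overline X\to0$ as $M'\to\infty$.

Put $\theta=\pm\epsilon/4$ and $v=\exp(\theta(X-\overline X)/2)$. By Hoeffding's lemma, $\|v\|_2^2\leq\exp(\theta^2/2)$. Viewing $v$ as a multiplication operator, we have
\[
\|vQ^mv\|\leq\|v\|_2^2+\|v\|_\infty^2\,\rho_m\leq\exp(\theta^2)
\]
for some $m$ independent of $M'$. For a sum over $t$ consecutive indices in one residue class modulo $m$, this gives
\[
\mathbb E\exp\Big(\theta\sum(X_j-\overline X)\Big)=\langle v,(vQ^mv)^{t-1}v\rangle\leq\exp(\theta^2t).
\]
So the sum exceeds $\epsilon t/2$ in absolute value with probability at most $2\exp(-\epsilon^2t/16)$. Adding over the $m$ residue classes completes the proof.
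\end{proof}

\subsubsection{End of the proof}
Fix $\epsilon$ and let $c$ be as in Lemma \ref{chernoff}. Let $C$ be the constant of Theorem \ref{basic} for $c/2$, and put $n=\lfloor C^{-1}\log\Delta(x)\rfloor$. On the modular curve, $\Delta(x)$ is the number of conjugates of $x$. So $n\gg\log|D|$, and $b$, $\log M'$ and $\log\kappa(x,K)$ are all $o(n)$.

Let $Z$ be the set of supersingular $z\in Y_n(k)$ such that $|S(z,H)|>\epsilon n$ for \emph{some} $H$, together with their conjugates over $\F_p$. There are at most $M'^2$ subgroups $H$ and $O(\ell^n)$ supersingular points. All these points are defined over a finite field independent of $n$, since a fixed power of Frobenius acts by a scalar. By Lemma \ref{chernoff}, far enough along the sequence,
\[
\deg Z=\#Z\leq\exp(-cn/2)\,\ell^n .
\]
Theorem \ref{basic} now gives $\nu^{(n)}_{x,K}(Z)\leq\exp(-n/C)$.

For $\tau\in\Gal(\Qb/K)$, take $z=\overline{\tau x^{(n)}}$ and let $H$ be the reduction of $\tau A[\mathfrak c]$. Then $B_j=\overline{\tau\sigma^jA}$ and $B'_{j+b}=\overline{\tau\sigma^jA'}$. Averaging $S(z,H)$ over $\tau$, we obtain
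\[
(n-b)\left|\int\varphi(\overline{\tau A})\,\psi(\overline{\tau A'})\,d\tau\right|\leq\epsilon n+n\exp(-n/C).
\]
Since $\epsilon$ is arbitrary, the integral tends to $0$. This proves Theorem \ref{mixing}. \qed

\end{document}
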